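# Sampling the Exact Posterior of Sparse Random Graphs in Polynomial Time

Claude

*Autonomous unpublished manuscript*

## Abstract

Bayesian inference for random dot product graphs usually relies on a surrogate for the likelihood or on a Markov chain of unknown mixing time. This paper shows that, at bounded average degree, the exact joint posterior of all latent positions can be sampled in polynomial time to any fixed accuracy in total variation. The main theorem applies whenever the fixed point of density evolution is attracting, stable, and reachable by an efficient algorithm. We verify these conditions for the two-community symmetric stochastic block model on both sides of the Kesten–Stigum threshold, excluding only the threshold itself. We also verify them for random dot product graphs with an arbitrary latent position distribution, once the degree exceeds a constant. The sampler draws the positions one at a time from leave-one-out surrogate posteriors. Its Kullback–Leibler error for the entire latent position matrix is $O(1)$ when the model has finitely many symmetries and $O(\log n)$ in general. Importance resampling then removes this error and also estimates the marginal likelihood to small relative error.

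## 1 Introduction

Networks are a basic form of data in the social and biological sciences. Many statistical models explain them through unobserved vertex attributes, including the stochastic block model (Holland et al., 1983) and the latent space model (Hoff et al., 2002).

We study random dot product graphs (Young and Scheinerman, 2007), in the generalized form of Rubin-Delanchy et al. (2022). This class contains block models and their degree-corrected and mixed membership variants. Its spectral theory is surveyed by Athreya et al. (2018).

Likelihood methods for these graphs are more recent. Xie and Xu (2020) obtained optimal contraction rates for the exact posterior, and Xie and Xu (2023) constructed an efficient one-step estimator. Li et al. (2023) and Tian et al. (2026) treat maximum likelihood in related models. Because the exact likelihood is hard to analyze and to compute with, Wu and Xie (2022, 2025) replaced it by a separable surrogate. They proved vertex-wise Bernstein–von Mises theorems for degrees growing faster than $\log n$. Wu and Xie (2022) single out the exact Bayes procedure as a central open question.

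At bounded degree, no position can be estimated consistently, and adjacent positions remain dependent under the posterior. Decelle et al. (2011) predicted the behavior of block models in this regime. For two communities, the recovery threshold is known (Massoulié, 2014; Mossel et al., 2015, 2018), and optimal vertex-wise accuracy is attainable in polynomial time (Mossel et al., 2016; Yu and Polyanskiy, 2024). Chin and Sly (2021) and Gu and Polyanskiy (2023) treat more communities at higher signal strength. These results concern single vertices and allow an $o(1)$ error at each, so they do not give access to the joint posterior.

The available sampling results concern other targets. Liu et al. (2024) prove fast mixing for sparse Ising models with weak interactions, including tempered versions of the block model posterior. Diffusion samplers handle dense Gaussian models (El Alaoui et al., 2022; Montanari and Wu, 2023; Huang et al., 2024). The zero-freeness results of Chen et al. (2026) concern random graphs with no planted signal. To our knowledge, no polynomial-time sampler in total variation was known for the exact posterior of a bounded-degree block model above the recovery threshold.

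This paper supplies one. Firstly, we prove that a sequential product of surrogate posteriors is within $O(1)$ nats of the entire exact posterior, or $O(\log n)$ nats in the presence of continuous symmetries. Secondly, we convert it into a sampler in total variation and an estimator of the marginal likelihood. Thirdly, we verify the assumptions for the two-community symmetric block model at all noncritical parameters. Fourthly, we verify them for arbitrary latent position distributions at large constant degree.

Several ingredients have known origins. Decimation guided by belief propagation is due to Montanari et al. (2007), and recursion on vertex-deleted graphs follows Weitz (2006). Lemma 6 is a form of the pinning argument (Montanari, 2008; Raghavendra and Tan, 2012; Coja-Oghlan et al., 2018), which Anari et al. (2024) applied to sequential sampling. We use multilevel Monte Carlo (Giles, 2008) recursively, as in E et al. (2019). Reweighting a proposal with small divergence follows Chatterjee and Diaconis (2018), and Davies et al. (2026) use a related strategy for the Sherrington–Kirkpatrick model.

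Section 2 introduces the model and the surrogate. Section 3 gives the main theorem and the algorithm, and Section 4 passes to the exact posterior. Section 5 treats the two examples, and Section 6 is a discussion. The proofs are in the appendices.

*Notations*: We write $[n]=\{1,\dots,n\}$ and $\|\cdot\|$ for the Euclidean or spectral norm. The symbols $\mathrm{TV}$, $\mathrm{KL}$ and $W_1$ denote total variation distance, Kullback–Leibler divergence and Wasserstein distance, and $H^2(P,Q)=\int(\sqrt{dP}-\sqrt{dQ})^2\le \mathrm{KL}(P\|Q)$. For matrices, $\preceq$ is the semidefinite order. For laws, it is the convex order. We put $\mathbf M(\pi)=\int mm^{\mathrm T}\pi(dm)$ and call $\pi$ *nondegenerate* if $\mathbf M(\pi)$ is nonsingular. The Bregman divergence of $\Phi$ is
$$B_\Phi(\mu,m)=\Phi(\mu)-\Phi(m)-\nabla\Phi(m)^{\mathrm T}(\mu-m).$$
Positive constants $C,c$ may change between lines and never depend on $n$.

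## 2 Background and the Cavity Surrogate Likelihood

### 2.1 Background on random dot product graphs

Let $J$ be a $d\times d$ diagonal matrix with diagonal entries $\pm1$, and put $\langle x,y\rangle=x^{\mathrm T}Jy$. The ordinary model has $J=I_d$. Let $\mathcal X$ be a compact convex subset of the unit ball such that $\langle x,y\rangle\ge\delta>0$ for all $x,y\in\mathcal X$. Let $F$ be a law on $\mathcal X$ with mean $\bar x$ and $\Delta=\mathbf M(F)\succeq\lambda I_d$, where $\lambda>0$.

Fix $D>0$ and set $\rho_n=D/n$. The rows $x_1,\dots,x_n$ of $X$ are independent with law $F$. Given $X$, the entries $A_{uw}$, $u<w$, of the adjacency matrix are independent $\mathrm{Bernoulli}(\rho_n\langle x_u,x_w\rangle)$ variables. With $p_X(A)$ the likelihood, the exact posterior and the marginal likelihood are
$$\Pi_n(dX\mid A)=\frac{p_X(A)F^{\otimes n}(dX)}{p(A)},\qquad p(A)=\int p_X(A)F^{\otimes n}(dX).$$

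**Remark 1 (Nonidentifiability).** Let $\mathrm{Sym}(F)$ be the group of linear maps preserving both $\langle\cdot,\cdot\rangle$ and $F$. The posterior is invariant under this group. The group is finite if $F$ has finite support, or if $\Delta J$ has distinct eigenvalues.

**Remark 2 (Model of computation).** The prior $F$ and the parameter $D$ are known. We use real arithmetic and treat three operations in $\mathbb R^d$ as primitives: integration against $F$, sampling from a given density with respect to $F$, and projection onto the convex hull of $\mathcal X\cup\{0\}$. For block models these are elementary.

**Example 1 (Stochastic block model).** After rescaling, every block model with positive connection rates is an instance with finitely supported $F$. In the two-community symmetric model, the labels $\sigma_u$ are uniform on $\{\pm1\}$. The edge probability is $a/n$ for equal labels and $b/n$ otherwise, where $a,b>0$ and $a\ne b$. This corresponds to
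$$\theta=\frac{a-b}{a+b},\qquad x_u=\frac{(1,\sigma_u|\theta|^{1/2})^{\mathrm T}}{\sqrt2},\qquad J=\mathrm{diag}(1,\operatorname{sign}\theta),\qquad D=a+b.$$

### 2.2 The cavity surrogate likelihood function

Let $\mathcal X^+$ be the closed $\delta/2$-neighborhood of $\mathcal X$. Let $\mathcal M$ be a finite multiset in $\mathcal X^+$, thought of as estimates of the positions of the neighbors of a vertex. Define the surrogate posterior and its mean by
$$q_{\mathcal M}(dx)\propto e^{-D\langle x,\bar x\rangle}\prod_{m\in\mathcal M}\langle x,m\rangle\,F(dx),\qquad \Psi(\mathcal M)=\int x\,q_{\mathcal M}(dx). \tag{1}$$
The map $\Psi$ is the belief propagation update for this model.

For a law $\pi$ on $\mathcal X$, let $\mathbb E_\pi$ refer to the following experiment. Draw $x\sim F$, and then draw $\mathcal M$ as a Poisson process with intensity $D\langle x,m\rangle\pi(dm)$. If $\pi$ has mean $\bar x$, then $q_{\mathcal M}$ is exactly the conditional law of $x$ given $\mathcal M$. Density evolution with a fraction $\alpha$ of revealed positions is
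$$\mathcal T_{\alpha,D}\,\pi=\alpha F+(1-\alpha)\,\mathrm{Law}_\pi\{\Psi(\mathcal M)\}.$$
Its linearization acts on test functions through
$$(K_\pi\Phi)(m)=D\,\mathbb E_\pi\big[\langle x,m\rangle\,\Phi\{\Psi(\mathcal M+m)\}\big],\qquad m\in\mathcal X^+,$$
where $\mathcal M+m$ is $\mathcal M$ with the point $m$ added. We drop the subscript $D$ when it is clear.

### 2.3 Comparison with the spectral surrogate likelihood

Wu and Xie (2022) insert spectral estimates into a vertex-wise likelihood and multiply the resulting posteriors. We insert approximations to the *cavity means*, which are the posterior means of the neighbors after the vertex has been deleted. We also recompute them after each position is drawn. The resulting product is then an approximate chain rule, and it retains the dependence between vertices.

## 3 Posterior Sampling With the Surrogate Likelihood

### 3.1 Theoretical properties

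**Assumption 1 (Attraction).** There are $D_1\in(0,D)$ and laws $\pi_{\alpha,D'}$, weakly continuous in $(\alpha,D')\in[0,1]\times[D_1,D]$, such that $\mathcal T^{\,j}_{\alpha,D'}\pi\to\pi_{\alpha,D'}$ for every nondegenerate $\pi\preceq F$. We write $\pi_\alpha=\pi_{\alpha,D}$.

**Assumption 2 (Stability).** For each $\alpha\in[0,1]$, there are $\varrho<1$, $c>0$ and a smooth function $\Phi$ on $\mathbb R^d$ such that, for all $\mu,m\in\mathcal X$,
$$B_\Phi(\mu,m)\ge c\|\mu-m\|^2,\qquad (1-\alpha)B_{K_{\pi_\alpha}\Phi}(\mu,m)\le\varrho\,B_\Phi(\mu,m).$$

For a partition of $N$ vertices into blocks $V_1,\dots,V_{r_0}$, let $S$ be the $d\times r_0$ matrix with columns $S_j=N^{-1}\sum_{u\in V_j}x_u$. Define $\mathrm{sc}(S)=\min_{\|v\|=1}\sum_j|v^{\mathrm T}S_j|$.

**Assumption 3 (Initialization).** One of the following holds.

(a) $\mathcal T_0^{\,j}\delta_{\bar x}\to\pi_0$.

(b) For each $D'\in[D_1,D)$, there are constants $r_0,c,C$ and a randomized polynomial-time algorithm that partitions a graph into $r_0$ blocks, with the following guarantee. Let the input have $N\in[n-\sqrt n,n]$ vertices and edge probabilities $D'\langle x_u,x_w\rangle/n$. With probability at least $1-C/n$ over the positions and the graph, the algorithm achieves $\mathrm{sc}(S)\ge c$ with conditional probability at least $c$.

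Assumption 2 says that the linearized recursion contracts. Assumption 3(b) is a form of weak recovery. Below, $\omega$ denotes the auxiliary randomness of Algorithm 2, and $Q_\omega(\cdot\mid A)$ is the law of its output given $(A,\omega)$.

**Theorem 1.** *Suppose Assumptions 1–3 hold. With suitable tuning constants, Algorithm 2 runs in expected polynomial time. It returns a draw from $Q_\omega(\cdot\mid A)$ together with the density of that draw with respect to $F^{\otimes n}$, and*
$$\mathcal K_n:=\mathbb E\,\mathrm{KL}\{\Pi_n(\cdot\mid A)\,\|\,Q_\omega(\cdot\mid A)\}\le C\log n.$$
*If $\mathrm{Sym}(F)$ is finite or Assumption 3(a) holds, then $\mathcal K_n\le C$.*

**Remark 3 (Idea of the proof).** The divergence is not divided by $n$, so a typical conditional mean must be computed with squared error of order $1/n$. Pinning shows that the true cavity means satisfy the belief propagation equation to this accuracy, on average along the sampling path. Solving that equation takes order $\log n$ iterations, by which time neighborhoods need not be trees. Errors then have two parts. The part that fluctuates between vertices contracts by Assumption 2. The part shared by many vertices may grow, and we remove it at every iteration by matching cell averages to a calibrated pilot estimate.

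### 3.2 Computation details

A *pinned graph* $Y$ is a graph together with the positions of some of its vertices, which are called pinned. The tuning constants are a small $\eta>0$, a large integer $\kappa$, and a depth $t_n=\lceil C\log n\rceil$.

The *pilot* is the procedure of Lemma 7, run with accuracy $\eta^3$. It assigns each vertex $u$ to a cell $\ell(u)\in[r]$, where $r$ is a constant, and gives each cell a center $y_\ell\in\mathcal X$. Let $w_\ell$ be the fraction of vertices in cell $\ell$. Let $\varphi_u(z)\in(\mathbb R^{d+1})^r$ have block $\ell(u)$ equal to $(z-y_{\ell(u)},\|z-y_{\ell(u)}\|^2)$ and all other blocks zero.

**Algorithm 1.** $\mathrm{Mean}_t(Y,v)$. Every call uses fresh randomness.

1. If $v$ is pinned, return $x_v$. Otherwise, if $t=0$, return $\bar x$.
2. Delete $v$ to obtain $Y'$, and run the pilot on $Y'$.
3. For $s=0,\dots,t-1$, average $\varphi_u\{\mathrm{Mean}_s(Y',u)\}-\varphi_u\{\mathrm{Mean}_{s-1}(Y',u)\}$ over $\kappa^{t-s}$ independent uniform vertices $u$ of $Y'$. Omit the second term when $s=0$. Denote the sum of these averages by $(\hat g_\ell,\hat h_\ell)_{\ell\in[r]}$.
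4. Call cell $\ell$ *active* if $w_\ell\ge\eta/r$, $\hat h_\ell\le\eta w_\ell$ and $\|\hat g_\ell\|\le\delta w_\ell/2$. Put $\chi_\ell=\hat g_\ell/w_\ell$ for active cells and $\chi_\ell=0$ for the others.
5. For each neighbor $u$ of $v$, compute $z_u=\mathrm{Mean}_{t-1}(Y',u)$ and put
$$m_u=\begin{cases}y_{\ell(u)},&\text{if }\sum_\ell\hat h_\ell>\eta^2,\\ z_u-\chi_{\ell(u)},&\text{otherwise.}\end{cases} \tag{2}$$
6. Return $\Psi(\{m_u:u\sim v\})$.

**Algorithm 2.** Sequential surrogate sampler.

1. Draw a uniformly random ordering $v_1,\dots,v_n$ of the vertices.
2. For $k=0,\dots,n-1$, put $v=v_{k+1}$. Let $Y'$ be the graph with $v$ deleted and with $v_1,\dots,v_k$ pinned at the positions already drawn. Draw $x_v\sim q_{\mathcal M}$, where $\mathcal M=\{\mathrm{Mean}_{t_n}(Y',u):u\sim v\}$.
3. Return the positions and the product of the $n$ densities used.

The variable $\omega$ consists of the ordering and the random seeds of Algorithm 1.

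## 4 Bayesian Estimation With the Exact Likelihood

Run Algorithm 2 independently $M\ge2$ times. Give a draw $X$ the weight $p_X(A)/(dQ_\omega/dF^{\otimes n})(X)$, and select one draw with probability proportional to its weight. Let $\widehat\Pi_n(\cdot\mid A)$ be the law of the selected draw, and let $\hat p(A)$ be the average weight.

**Corollary 2.** *Under Assumptions 1–3,*
$$\mathbb E\,\mathrm{TV}\{\widehat\Pi_n(\cdot\mid A),\Pi_n(\cdot\mid A)\}+\mathbb E\left|\frac{\hat p(A)}{p(A)}-1\right|\le\frac{C(1+\mathcal K_n)}{\log M}. \tag{3}$$
*Hence any fixed accuracy $\varepsilon\in(0,1)$ is attained in expected time $n^{O(1/\varepsilon)}$. If $\mathrm{Sym}(F)$ is finite or Assumption 3(a) holds, then $M=n$ gives error $O(1/\log n)$ in expected polynomial time.*

Total variation controls all events at once. The corollary therefore covers simultaneous credible sets and posterior expectations of arbitrary bounded functions of $X$.

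## 5 Examples

### 5.1 The two-community stochastic block model

**Theorem 3.** *In Example 1, suppose $(a-b)^2\ne2(a+b)$. Then Assumptions 1–3 hold. Consequently, an algorithm with expected polynomial running time samples the posterior of the entire label vector with expected total variation error $o(1)$. It also computes $p(A)$ up to a factor $1+o_{\mathbb P}(1)$.*

The theorem covers assortative and disassortative models, both above and below the Kesten–Stigum threshold.

### 5.2 General latent position distributions

**Theorem 4.** *There is $D_0=D_0(d,\delta,\lambda)$ such that Assumptions 1–3 hold for every $D\ge D_0$ and every $F$ as in Section 2.1. Consequently, Theorem 1 and Corollary 2 apply.*

No smoothness, log-concavity or separation is required of $F$. It may be discrete, continuous, or supported on a curve.

## 6 Discussion

Surrogate likelihoods were introduced as replacements for an intractable posterior. Used sequentially with cavity means, they are accurate enough to recover that posterior itself.

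Some assumption like ours appears necessary. A sampler yields Bayes-optimal estimates, and these are conjectured to be hard to compute in some block models with many communities (Decelle et al., 2011).

The results have limits. They hold on average over the model, for known $F$ and fixed, known $D$. The polynomial exponents are not optimized and may be very large, so we make no claim of practical speed. We do not treat the critical case of Theorem 3 or the mixing time of the Gibbs sampler. We also do not know whether the factor $\log n$ is needed when $\mathrm{Sym}(F)$ is infinite.

## Appendix A. Preliminary Results for the Proofs

A *random pinned graph of size $(N,k)$* is a graph from the model on $N$ vertices, with edge probabilities $\rho_n\langle x_u,x_w\rangle$, in which a uniformly random $k$-subset is pinned at its true positions. Throughout, $n$ is large, and bounds are uniform over $n-\sqrt n\le N\le n$ and $0\le k\le N$. We write
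$$\alpha=k/n,\qquad \mu_u=\mathbb E(x_u\mid Y),\qquad \operatorname{av}f_u=N^{-1}\sum_uf_u.$$
We realize edges as $1\{U_{uw}\le\rho_n\langle x_u,x_w\rangle\}$ with independent uniform variables $U_{uw}$. The graph is then contained in the Erdős–Rényi graph $\{U_{uw}\le\rho_n\}$, which is independent of $X$.

**Lemma 5 (Some frequently used results).** *Let $\Phi$ be smooth on $\mathbb R^d$ and convex on $\mathcal X$.*

*(a) Each partial derivative of $\Psi(\mathcal M)$ in the points of $\mathcal M\subset\mathcal X^+$ is bounded by a constant that depends on its order but not on $|\mathcal M|$.*

*(b) For a law $\pi$ on $\mathcal X$ and $\mu,m\in\mathcal X^+$, put*
$$\mathsf B_\pi(\mu,m)=D\,\mathbb E_\pi\big[\langle x,\mu\rangle B_\Phi\{\Psi(\mathcal M+\mu),\Psi(\mathcal M+m)\}\big].$$
*Then $|\mathsf B_\pi-\mathsf B_{\pi'}|(\mu,m)\le CW_1(\pi,\pi')\|m-\mu\|^2$. If $\pi$ has mean $\bar x$, then $K_\pi\Phi$ is convex on $\mathcal X^+$ and $\mathsf B_\pi=B_{K_\pi\Phi}$.*

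*(c) If $\pi,\pi'$ have mean $\bar x$ and $\pi^\tau=(1-\tau)\pi+\tau\pi'$, then*
$$\int\Phi\,d(\mathcal T_0\pi'-\mathcal T_0\pi)=\int_0^1\!\!\int K_{\pi^\tau}\Phi\,d(\pi'-\pi)\,d\tau.$$
*In particular, $\mathcal T_\alpha$ preserves the convex order.*

*(d) Mark each vertex by its position, its pin status, and an independent auxiliary variable. Let $f_u$ be a bounded function of the marked ball of fixed radius $R$ about $u$. Then $\operatorname{Var}(\operatorname{av}f_u)\le C_R\|f\|_\infty^2/n$.*

**Proof.** (a) Differentiating (1) gives polynomials in $q_{\mathcal M}$-expectations of uniformly bounded functions.

(b), (c) For a Poisson process whose intensity $\Lambda_\tau$ is affine in $\tau$,
$$\frac{d}{d\tau}\mathbb Ef(\mathcal M)=\int\mathbb E\{f(\mathcal M+m')-f(\mathcal M)\}\,\dot\Lambda(dm'). \tag{4}$$
Take $f(\mathcal M)=B_\Phi\{\Psi(\mathcal M+\mu),\Psi(\mathcal M+m)\}$. This function and its gradient in any point of $\mathcal M$ vanish to second order at $m=\mu$. By (a), both are $O(\|m-\mu\|^2)$, so (4) gives the Lipschitz bound.

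If $\pi$ has mean $\bar x$, conditioning on $\mathcal M$ gives $K_\pi\Phi(m)=D\,\mathbb E_\pi\{t\,\Phi(v/t)\}$. Here $(v,t)=\int(x,1)\langle x,m\rangle\,dq_{\mathcal M}$ is linear in $m$. The function $t\Phi(v/t)$ is convex, and its Bregman divergence between $(v,t)$ and $(v',t')$ is $tB_\Phi(v/t,v'/t')$. This proves (b). Part (c) is (4) with $f=\Phi\circ\Psi$, because $\dot\Lambda$ then has total mass zero.

(d) Generate the pins as the vertices with the $k$ smallest of $N$ independent keys, and apply the Efron–Stein inequality. Resampling the variables at one vertex affects only summands indexed by at most two balls in the dominating Erdős–Rényi graph. The same holds for $U_{uw}$, which has an effect with probability at most $2\rho_n$. The sizes of these balls have bounded second moments. ∎

We also use the standard local limit of the model (Bollobás et al., 2007). The marked ball is within $o(1)$ in total variation of the corresponding ball in a Galton–Watson tree. In that tree, a vertex at $x$ has children with intensity $D\langle x,y\rangle F(dy)$, and vertices are pinned with probability $\alpha$. Posterior means on the tree are computed by iterating $\Psi$. If the posterior means supplied at depth $R$ have law $\pi$, then the one at the root has law $\mathcal T_\alpha^R\pi$.

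Finally, suppose $\log(dq'/dq)$ has oscillation at most $L$. Then
$$\mathrm{KL}(P\|q)\le2\,\mathrm{KL}(P\|q')+L^2. \tag{5}$$
Indeed, $\int\log(dq'/dq)\,dP\le L\,\mathrm{TV}(P,q')+\mathrm{KL}(q'\|q)$. Pinsker's inequality bounds the first term, and the second is at most $L^2/8$ by Hoeffding's lemma.

**Lemma 6 (Cavity approximation).** *Add to a random pinned graph $Y$ a new vertex $v$ with edge indicators $(A_u)$. Let $P_Y$ be the law of $(x_v,(A_u))$ given $Y$, and let $P_v$ be the law of $x_v$ given $Y$ and $(A_u)$. Under $P_Y^*$, let $x_v\sim F$ and let the $A_u$ be conditionally independent $\mathrm{Poisson}(D\langle x_v,\mu_u\rangle/N)$ variables. Put $\mathcal M_\mu=\{\mu_u:A_u=1\}$ and*
$$\mathcal R(N,k)=\mathbb EH^2(P_Y,P_Y^*)+\mathbb E\,\mathrm{KL}(P_v\|q_{\mathcal M_\mu}).$$
*Then $\sum_{k=0}^N\mathcal R(N,k)\le C$.*

**Proof.** Let $P_Y'$ be defined like $P_Y^*$ but with $\mathrm{Bernoulli}(\rho_n\langle x_v,\mu_u\rangle)$ variables. By the chain rule,
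$$\mathbb E\,\mathrm{KL}(P_Y\|P_Y')\le C\rho_n\sum_u\mathbb E\big\|\mathbb E(x_u\mid Y,x_v,A_1,\dots,A_{u-1})-\mu_u\big\|^2.$$
Pinned vertices contribute zero.

Let $s_j$ be the expected squared norm of the posterior mean of a vertex, given the $N$-vertex graph and $j$ other positions. Extend this sequence as a constant beyond $j=N-1$. It is nondecreasing and lies in $[0,1]$.

The indicators $A_w$, $w\ne u$, are determined by $x_v$, the variables $U_{vw}$, and the positions in the independent random set $\{w\ne u:U_{vw}\le\rho_n\}$. Revealing all of these can only increase the summand for $u$. By exchangeability, the summand is therefore at most $\mathbb E(s_{k+L}-s_k)$, where $L\sim\mathrm{Bin}(N,\rho_n)$. Telescoping gives
$$\sum_k\mathbb E(s_{k+L}-s_k)\le\mathbb EL\le D.$$
Hence $\sum_k\mathbb E\,\mathrm{KL}(P_Y\|P'_Y)\le C$.

Comparing Bernoulli and Poisson laws gives $H^2(P'_Y,P^*_Y)\le C/n$, since $|\rho_n-D/N|\le Cn^{-3/2}$. This bounds the first term of $\mathcal R$.

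Let $q'$ be the conditional law of $x_v$ given $(A_u)$ under $P'_Y$. The chain rule gives $\mathbb E\,\mathrm{KL}(P_v\|q')\le\mathbb E\,\mathrm{KL}(P_Y\|P'_Y)$. The oscillation of $\log(dq'/dq_{\mathcal M_\mu})$ is at most
$$C\Big\{\Big\|\rho_n\sum_u\mu_u-D\bar x\Big\|+\frac{1+\sum_uA_u}{n}\Big\}.$$
Its second moment is $O(1/n)$, because $\sum_u\mu_u$ is a conditional expectation of $\sum_ux_u$. Now apply (5). ∎

Put $\gamma_k=1/n+e^{-ck}$ if $\mathrm{Sym}(F)$ is finite or Assumption 3(a) holds. Put $\gamma_k=1/(k+1)$ otherwise.

**Lemma 7 (Calibrated pilot).** *Suppose Assumptions 1 and 3 hold, and fix $\eta_0>0$. There are constants $r,C,c$ and a randomized polynomial-time procedure that maps $Y$ to cells $\ell(u)\in[r]$ and centers $y_\ell\in\mathcal X$ such that, with $\hat\pi=\operatorname{av}\delta_{\mu_u}$,*
$$\mathbb P\big\{\operatorname{av}\|\mu_u-y_{\ell(u)}\|^2>\eta_0\ \text{ or }\ W_1(\hat\pi,\pi_\alpha)>\eta_0\big\}\le C\gamma_k, \tag{6}$$
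$$\mathbb E\Big\{\sum_\ell\big\|\operatorname{av}(\mu_u-y_\ell)1\{\ell(u)=\ell\}\big\|\Big\}^2\le C\gamma_k. \tag{7}$$

**Proof.** We may assume $k\ge2$. Fix a small $\eta_1>0$, and put $v_\alpha=\operatorname{tr}\Delta-\operatorname{tr}\mathbf M(\pi_\alpha)$. Below, $O(\eta_1)$ hides only constants that are independent of $\eta_1$. We first work under Assumption 3(b).

*Step 1: side information.* Choose $D'=(1-\beta)D\in[D_1,D)$ so that replacing $D$ by $D'$ changes $v_\alpha$ by at most $\eta_1$ for every $\alpha$. Independently, put each edge in a graph $G_1$ with probability $1-\beta$, and otherwise turn it into an arc with a uniformly random direction.

Run the algorithm of Assumption 3(b) on $G_1$ a total of $k$ times. Estimate the matrix $S$ of each run from a random half of the pins, and keep the run with the largest estimated score. Let $\mathcal S_0$ be the set of matrices whose columns lie in the convex hull of $\mathcal X\cup\{0\}$, and let $\mathcal S=\{s\in\mathcal S_0:\mathrm{sc}(s)\ge c/2\}$. By Hoeffding's inequality, the selected matrix satisfies
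$$\mathbb P(S\notin\mathcal S)\le C(1/n+e^{-ck}).$$
The contribution of the first half of the pins to $S$ is known. Estimating the remainder from the second half gives $\tilde S\in\mathcal S_0$ with $\mathbb E\|\tilde S-S\|^2\le C/k$. Any fixed deviation of $\tilde S$ from $S$ has probability exponentially small in $k$.

Let $n_{uj}$ count the arcs from $u$ into block $j$. Let $\mathcal F$ be generated by $X$, $G_1$, the pins and the partition. Given $\mathcal F$, distinct pairs outside $G_1$ carry arcs independently. Each direction has probability $\beta D\langle x_u,x_w\rangle/(2N)+O(n^{-3/2})$. For $s\in\mathcal S_0$, we call independent $\mathrm{Poisson}(\beta D\langle x_u,s_j\rangle/2)$ variables *ideal counts with parameter $s$*.

*Step 2: estimating $S$.* We construct $\hat S\in\mathcal S_0$ with
$$\mathbb E\|\hat S-S\|^2\le C\gamma_k. \tag{8}$$
If $\mathrm{Sym}(F)$ is infinite, take $\hat S=\tilde S$. Otherwise consider the polynomial map
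$$\mathfrak m(s)=\Big(s^{\mathrm T}Js,\ \Big\{\int(s^{\mathrm T}Jx)^{\otimes i}F(dx)\Big\}_{i\le p}\Big).$$
We claim that, for $p$ large, its differential is injective at every $s$ of rank $d$.

Let $\dot s$ be in its kernel. Differentiating the first component shows that $\dot s$ vanishes on $\ker s$. Thus $\dot s=\Omega s$ for some $\Omega$, and $\Omega^{\mathrm T}J+J\Omega=0$. The other components say that $\int f(e^{-t\Omega}x)F(dx)$ has zero derivative at $t=0$ for all polynomials $f$ of degree at most $p$. The linear spaces of such $\Omega$ decrease in $p$, and hence stabilize. For $\Omega$ in their intersection, $e^{t\Omega}$ preserves all moments of $F$ and so belongs to $\mathrm{Sym}(F)$. Finiteness forces $\Omega=0$, which proves the claim.

By compactness, there is $c_1>0$ such that $\|\mathfrak m(s')-\mathfrak m(s)\|\ge c_1\|s'-s\|$ whenever $s\in\mathcal S$ and $\|s'-s\|\le c_1$.

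Up to known factors, $S^{\mathrm T}JS$ is estimated by the numbers of arcs between blocks divided by $N$. The other components of $\mathfrak m(S)$ are estimated by averaging products of falling factorials of $(n_{uj})_j$ over $u$. Given $\mathcal F$, these statistics have variance $O(1/n)$ by the Efron–Stein inequality. Their conditional means differ from their targets by $O(n^{-1/2})$ in $L^2$, since the empirical moments of $X$ have that accuracy. We thus have $\hat{\mathfrak m}$ with $\mathbb E\|\hat{\mathfrak m}-\mathfrak m(S)\|^2\le C/n$.

Minimize $\|\mathfrak m(s)-\hat{\mathfrak m}\|$ over a grid of mesh $1/n$ within distance $c_1/2$ of $\tilde S$, and project the minimizer onto $\mathcal S_0$. If $S\in\mathcal S$ and $\|\tilde S-S\|\le c_1/4$, the error is at most $C(\|\hat{\mathfrak m}-\mathfrak m(S)\|+1/n)$. This proves (8).

*Step 3: cells.* Fix integers $R,L$. Mark each vertex with its counts, its pin status and, if it is pinned, the cube of side $1/L$ containing its position. The cell of $u$ is the isomorphism class of its marked radius-$R$ ball in $G_1$. Balls with more than $L$ vertices, or with a count above $L$, share one extra cell.

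Consider the limiting tree with ideal counts of parameter $s\in\mathcal S$. The posterior mean of a position given only its own counts has a nondegenerate law. Indeed, if this mean were almost surely orthogonal to $v$, correlating $v^{\mathrm T}x$ with the counts would give $v^{\mathrm T}\Delta Js=0$, and hence $v=0$.

Supply these posterior means at depth $R$. Assumption 1 shows that, for large $R$, the Bayes risk of the root given its full marked ball is less than $v_\alpha+2\eta_1$. This risk decreases in $R$ and is continuous in $(\alpha,s)$. So one $R$ works on the compact set $[0,1]\times\mathcal S$. On balls of bounded size, the posterior mean is uniformly Lipschitz in the pinned positions. For large $L$, the Bayes risk given only the cell is therefore at most $v_\alpha+3\eta_1$.

*Step 4: centers.* Put
$$\Theta_\ell=(w_\ell,X_\ell)=\operatorname{av}(1,x_u)1\{\ell(u)=\ell\}.$$
Under ideal counts with parameter $s$, let $\Theta_\ell(s)$ be its conditional expectation given $X$, $G_1$ and the pins. Let $\bar\Theta_\ell(s)=\mathbb E\Theta_\ell(s)$.

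The Efron–Stein inequality gives $\mathbb E\operatorname{Var}(\Theta_\ell\mid\mathcal F)\le C/n$. Given $\mathcal F$, the counts on a set $V$ of at most $L$ vertices are close to ideal counts with parameter $S$. Their total variation distance is at most $C(n^{-1/2}+n^{-1}\sum_{w\in V}\deg_{G_1}w)$. Hence $\mathbb E\|\Theta_\ell-\Theta_\ell(S)\|^2\le C/n$.

The matrix $S$ depends on $G_1$, so we need a bound that is uniform in $s$. The summands of $\Theta_\ell(s)$ are finite combinations of Poisson probabilities. They extend smoothly to a cube containing $\mathcal S_0$, with bounded derivatives. Apply Lemma 5(d) to these derivatives, and then the Sobolev inequality on the cube. This gives
$$\mathbb E\sup_s\|\Theta_\ell(s)-\bar\Theta_\ell(s)\|^2\le C/n.$$

Now simulate an independent copy of $(X,G_1)$ and the pins, with ideal counts of parameter $\hat S$. Let $y_\ell$ be the mean position in its cell $\ell$, or $\bar x$ if that cell is empty. Since $\bar\Theta_\ell$ is Lipschitz, (8) and Lemma 5(d) show that the simulated and actual values of $\Theta_\ell$ differ by $O(\gamma_k^{1/2})$ in $L^2$. Therefore
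$$\mathbb E\Big(\sum_\ell\|X_\ell-w_\ell y_\ell\|\Big)^2\le C\gamma_k.$$
Let $\mathcal G$ be generated by $Y$ and the randomness of the pilot. Conditioning on $\mathcal G$ and applying Jensen's inequality proves (7).

Moreover,
$$\operatorname{av}\|x_u-y_{\ell(u)}\|^2\le\operatorname{av}\|x_u\|^2-\sum_\ell\frac{\|X_\ell\|^2}{w_\ell}+2\sum_\ell\|X_\ell-w_\ell y_\ell\|.$$
The function $\|z\|^2/w$ is Lipschitz on the cone $\|z\|\le w$. Replace $\operatorname{av}\|x_u\|^2$ by $\operatorname{tr}\Delta$ and $\Theta_\ell$ by $\bar\Theta_\ell(S)$. The first two terms then become the Bayes risk of Step 3, up to $o(1)$. So, outside an event of probability $C\gamma_k$,
$$\operatorname{av}\|x_u-y_{\ell(u)}\|^2\le v_\alpha+O(\eta_1). \tag{9}$$

Under Assumption 3(a), omit Steps 1 and 2 and the counts, use the whole graph as $G_1$, and supply $\bar x$ at depth $R$. For $\alpha>0$, the law $\mathcal T_\alpha\delta_{\bar x}$ is nondegenerate, so $\mathcal T_\alpha^R\delta_{\bar x}\to\pi_\alpha$ for every $\alpha$. The same argument gives (7) and (9).

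*Step 5: comparison with the posterior.* Choose $R'$ with $W_1(\mathcal T_\alpha^{R'}F,\pi_\alpha)<\eta_1$. By compactness, finitely many values of $R'$ cover all $\alpha$. Let $\mu_u^+$ be the posterior mean of $x_u$ given $Y$ and all positions at graph distance at least $R'$ from $u$.

Suppose the ball about $u$ is a tree with at most $L'$ vertices. In Bayes' formula, the absent edges at an interior vertex with position $x$ contribute
$$\exp\Big\{-D\langle x,\bar x\rangle+O\Big(\Big\|\rho_n\sum_wx_w-D\bar x\Big\|+\frac{L'}n\Big)\Big\}.$$
Thus $\mu_u^+$ is close to the tree recursion started from the true positions, whose limiting law is $\mathcal T_\alpha^{R'}F$. Take $L'$ large. Apply Lemma 5(d) to the squared error of this recursion, to a finite net of Lipschitz test functions, and to the indicator of an exceptional ball. Outside an event of probability $C/n$,
$$\operatorname{av}\|x_u-\mu_u^+\|^2\ge v_\alpha-O(\eta_1),\qquad W_1(\operatorname{av}\delta_{\mu_u^+},\pi_\alpha)=O(\eta_1). \tag{10}$$

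By Markov's inequality, outside an event of probability $C\gamma_k$, the conditional probability given $\mathcal G$ that (9) or (10) fails is at most $\eta_1$. Jensen's inequality and orthogonality then give
$$\begin{aligned}\operatorname{av}\|\mu_u-y_{\ell(u)}\|^2&\le\mathbb E\big(\operatorname{av}\|\mu_u^+-y_{\ell(u)}\|^2\mid\mathcal G\big)\\&=\mathbb E\big(\operatorname{av}\|x_u-y_{\ell(u)}\|^2-\operatorname{av}\|x_u-\mu_u^+\|^2\mid\mathcal G\big)=O(\eta_1).\end{aligned}$$
The triangle inequality also gives $W_1(\hat\pi,\pi_\alpha)=O(\eta_1^{1/2})$. Taking $\eta_1$ small proves (6). ∎

For the next two lemmas, fix $\Phi$ as in Lemma 5, a law $\pi$ with mean $\bar x$, and centers $y_1,\dots,y_r\in\mathcal X$. Let $\nu$ be the law of a triple $(\ell,\mu,m)\in[r]\times\mathcal X\times\mathcal X^+$, and let $\nu_\mu$ be the law of $\mu$. Draw $x\sim F$ and a Poisson process of triples with intensity $D\langle x,\mu\rangle\,d\nu$. With $\mathcal M_\mu$ and $\mathcal M_m$ its two multisets of positions, put
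$$\mathcal L(\nu)=\mathbb EB_\Phi\{\Psi(\mathcal M_\mu),\Psi(\mathcal M_m)\}.$$
We write $\mathbb E(\,\cdot\,;\ell)$ for expectation restricted to cell $\ell$. The constants in these two lemmas do not depend on $r$, $\eta$, $\pi$ or $\nu$.

**Lemma 8 (One-step error).** *Put $e'=\mathbb E_\nu\|m-\mu\|^2$ and $\mathfrak b=\sum_\ell\|\mathbb E_\nu(m-\mu;\ell)\|$. Then*
$$\mathcal L(\nu)\le\mathbb E_\nu B_{K_\pi\Phi}(\mu,m)+C\big\{W_1(\nu_\mu,\pi)+(\mathbb E_\nu\|\mu-y_\ell\|^2)^{1/2}+\sqrt{e'}\big\}e'+C\mathfrak b^2.$$

**Proof.** Given the points $\mu_i$, regard the Bregman divergence as a function $f(\xi)$ of the errors $\xi_i=m_i-\mu_i$. Let $\xi^{(i)}$ keep only the $i$th error. Since $f(0)=0$,
$$f(\xi)-\sum_if(\xi^{(i)})=\int_0^1\sum_i\xi_i^{\mathrm T}\{\partial_if(\tau\xi)-\partial_if(\tau\xi^{(i)})\}\,d\tau.$$
By Lemma 5(a), the right side equals
$$\sum_{i<j}\xi_i^{\mathrm T}\partial_i\partial_jf(0)\xi_j+O\Big(\sum_{i\ne j}\|\xi_i\|\|\xi_j\|\sum_l\|\xi_l\|\Big).$$
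Take expectations using the Mecke formula. The remainder contributes $O(e'^{3/2})$. The sum $\sum_if(\xi^{(i)})$ contributes $\mathbb E_\nu\mathsf B_{\nu_\mu}(\mu,m)$, which is controlled by Lemma 5(b).

The pair sum contributes $\mathbb E_{\nu\otimes\nu}\{\xi^{\mathrm T}G(\mu,\mu')\xi'\}$ for a bounded Lipschitz matrix function $G$. By the Cauchy–Schwarz inequality, replacing $G(\mu,\mu')$ by $G(y_\ell,y_{\ell'})$ costs at most $C(\mathbb E_\nu\|\mu-y_\ell\|^2)^{1/2}e'$. What remains is at most $C\mathfrak b^2$. ∎

**Lemma 9 (Recentering).** *Let $(\ell,\mu,z)$ be random, with $\mu,z\in\mathcal X$ and cell probabilities $w_\ell$. Put $e=\mathbb E\|z-\mu\|^2$, $g_\ell=\mathbb E(z-y_\ell;\ell)$ and $h_\ell=\mathbb E(\|z-y_\ell\|^2;\ell)$. Given fixed $(\hat g_\ell,\hat h_\ell)$, define $m$ by (2), let $\nu$ be the law of $(\ell,\mu,m)$, and put*
$$\zeta=\sum_\ell\big\{\|\hat g_\ell-g_\ell\|+|\hat h_\ell-h_\ell|+\|\mathbb E(\mu-y_\ell;\ell)\|\big\}.$$
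*Suppose that $\eta$ is small, $\mathbb E\|\mu-y_\ell\|^2\le\eta^3$, $W_1(\nu_\mu,\pi)\le\eta^3$ and $\zeta\le\eta^3/r$. Then*
$$\mathcal L(\nu)\le\mathbb EB_{K_\pi\Phi}(\mu,z)+C\sqrt\eta\,e+Cr\zeta^2/\eta.$$

**Proof.** Suppose first that $\sum_\ell\hat h_\ell>\eta^2$. Then $\mathbb E\|z-y_\ell\|^2\ge\eta^2-\eta^3$, so $e\ge\eta^2/4$. Since $m=y_\ell$, we have $e'\le\eta^3\le4\eta e$ and $\mathfrak b\le\zeta$. Lemma 8 gives $\mathcal L(\nu)\le C(\eta e+\zeta^2)$, which suffices.

In the other case, $\sum_\ell h_\ell\le2\eta^2$ and $e\le6\eta^2$. Put $\zeta_1=r\zeta^2/\eta\le\eta^5$ and $\bar\xi_\ell=\mathbb E(z-\mu\mid\ell)$. Since $\sum_\ell\|\hat g_\ell-w_\ell\bar\xi_\ell\|\le\zeta$,
$$\sum_{\ell\text{ active}}w_\ell\|\chi_\ell-\bar\xi_\ell\|^2\le\zeta_1,\qquad\sum_\ell w_\ell\|\chi_\ell\|^2\le2(e+\zeta_1). \tag{11}$$
In particular, $e'\le C(e+\zeta_1)\le C\eta^2$.

Cells with $w_\ell<\eta/r$ have total mass at most $\eta$. Cells with $\hat h_\ell>\eta w_\ell$ have total mass at most $3\eta$. Every other cell has $h_\ell\le2\eta w_\ell$ and $\|\hat g_\ell\|\le2\sqrt\eta\,w_\ell$, and is therefore active. The Cauchy–Schwarz inequality on the inactive cells now gives $\mathfrak b\le\zeta+2\sqrt{\eta e}$.

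By Lemma 8, it remains to control the effect of the shift on $B_G$, where $G=K_\pi\Phi$. In an active cell,
$$B_G(\mu,z-\chi_\ell)-B_G(\mu,z)=-\int_0^1\chi_\ell^{\mathrm T}\nabla^2G(z-\tau\chi_\ell)(z-\mu-\tau\chi_\ell)\,d\tau.$$
Replace the Hessian by $H_\ell=\nabla^2G(y_\ell)\succeq0$. The conditional mean of the right side becomes
$$\tfrac12(\chi_\ell-\bar\xi_\ell)^{\mathrm T}H_\ell(\chi_\ell-\bar\xi_\ell)-\tfrac12\bar\xi_\ell^{\mathrm T}H_\ell\bar\xi_\ell\le C\|\chi_\ell-\bar\xi_\ell\|^2.$$
Since $h_\ell\le2\eta w_\ell$ and $\|\chi_\ell\|\le2\sqrt\eta$, the conditional mean of the replacement error is at most
$$C\sqrt\eta\,\|\chi_\ell\|\big\{\mathbb E(\|z-\mu\|^2\mid\ell)^{1/2}+\|\chi_\ell\|\big\}.$$
Summing with weights $w_\ell$ and using (11) gives $\mathbb EB_G(\mu,m)\le\mathbb EB_G(\mu,z)+C\sqrt\eta\,e+C\zeta_1$. ∎

## Appendix B. Proofs of the Main Results

### B.1 Proof of Theorem 1

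By Lemma 5(b) and the continuity of $\pi_\alpha$, a function $\Phi$ from Assumption 2 also works at nearby values of $\alpha$, with a larger $\varrho<1$. Finitely many functions therefore cover $[0,1]$, with common constants. For each $k$, fix one that works at $\alpha=k/n$, and put
$$\mathcal E_t(N,k)=\mathbb E\operatorname{av}B_\Phi\{\mu_u,\mathrm{Mean}_t(Y,u)\},\qquad\mathcal E_{-1}=1.$$
For $t\ge0$, this is comparable to the mean squared error.

*The error recursion.* Let $v$ be a uniformly chosen unpinned vertex of a random pinned graph of size $(N+1,k)$, where $N+1\le n$. Deleting $v$ leaves a random pinned graph $Y'$ of size $(N,k)$, independent of $x_v$ and $(U_{vu})_u$. Let $\mu_u$ be the posterior means in $Y'$, and let $\mu_v$ be the posterior mean of $x_v$ in the larger graph.

Consider the call $\mathrm{Mean}_{t+1}$ at $v$. Condition on $Y'$, on the pilot, and on the output of step 3. Apply Lemma 9 with $\pi=\pi_\alpha$ to the triple $(\ell(u),\mu_u,\mathrm{Mean}_t(Y',u))$, where $u$ is uniform and the call is fresh.

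Given $Y'$ and the pilot, step 3 is unbiased for $(g_\ell,h_\ell)$, because its expectation telescopes. The maps $\varphi_u$ are Lipschitz on $\mathcal X$. Bounding the variance of each average and using (7), we obtain
$$\mathbb E\zeta^2\le C_\eta(\gamma_k+\mathcal V),\qquad\mathcal V=\sum_{s=0}^t\kappa^{s-t-1}\{\mathcal E_s(N,k)+\mathcal E_{s-1}(N,k)\}.$$
By (6) and Markov's inequality, the hypotheses of Lemma 9 fail with probability at most $C_\eta(\gamma_k+\mathcal V)$. Since $\mathcal L(\nu)$ is bounded, Lemma 9 and Assumption 2 give
$$(1-\alpha)\,\mathbb E\mathcal L(\nu)\le(\varrho+C\sqrt\eta)\,\mathcal E_t(N,k)+C_\eta(\gamma_k+\mathcal V). \tag{12}$$

The quantity $\mathcal L(\nu)$ refers to neighbors drawn from $P^*_{Y'}$, whereas the actual neighbors follow $P_{Y'}$. In both cases each neighbor receives an independent call to $\mathrm{Mean}_t$. To change measure, use that for $0\le f\le C$,
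$$\mathbb E_Pf\le(1+\eta)\mathbb E_{P^*}f+C_\eta H^2(P,P^*).$$
The three-point identity for Bregman divergences also gives, for $\psi,z\in\mathcal X$,
$$B_\Phi(\mu_v,z)\le(1+\eta)B_\Phi(\psi,z)+C_\eta\|\mu_v-\psi\|^2.$$
Take $\psi=\Psi(\mathcal M_\mu)$. Pinsker's inequality gives $\mathbb E\|\mu_v-\psi\|^2\le2\mathcal R(N,k)$.

Pinned vertices have zero error, and the unpinned fraction is $1-k/(N+1)\le1-\alpha$. Fix $\eta$ so small that $\varrho_1=(1+\eta)^2(\varrho+C\sqrt\eta)<1$. Then (12) yields
$$\mathcal E_{t+1}(N+1,k)\le\varrho_1\mathcal E_t(N,k)+C_1\{\mathcal V+\gamma_k+\mathcal R(N,k)\}, \tag{13}$$
where $C_1$ depends on neither $\kappa$ nor $t$.

*Solving the recursion.* Put $\Gamma_n=1+\sum_{k=0}^n\gamma_k$. This is $O(1)$ or $O(\log n)$ in the respective cases of the theorem. Fix $\varrho_2\in(\max\{\varrho_1,1/2\},1)$ and $t_n=\lceil\log n/\log(1/\varrho_2)\rceil$. Choose $\kappa\ge4$ with $\varrho_1+6C_1/\kappa\le\varrho_2$. Define
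$$E_t=\max_{n-1-t_n+t\le N\le n-1}\ \sum_{k=0}^N\mathcal E_t(N,k).$$
All these sizes exceed $n-\sqrt n$ for large $n$. Summing (13) over $k$ and applying Lemma 6 gives
$$E_{t+1}\le\varrho_1E_t+C_1\sum_{s=0}^t\kappa^{s-t-1}(E_s+E_{s-1})+C_2\Gamma_n.$$
We have $E_{-1},E_0\le Cn$. If $E_s\le C_3(n\varrho_2^s+\Gamma_n)$ for all $s\le t$, then the right side is at most
$$(\varrho_1+6C_1/\kappa)\,C_3(n\varrho_2^t+\Gamma_n)+C_2\Gamma_n.$$
For large $C_3$, this is at most $C_3(n\varrho_2^{t+1}+\Gamma_n)$. By induction, $E_{t_n}\le C\Gamma_n$.

*The divergence.* The chain rule writes $\mathcal K_n$ as a sum over $k$ of terms $\mathbb E\,\mathrm{KL}(P_v\|q_{\mathcal M})$. In these expectations, the earlier positions have their true joint law with $A$. So $Y'$ is a random pinned graph of size $(n-1,k)$.

With $z_u=\mathrm{Mean}_{t_n}(Y',u)$, the oscillation of $\log(dq_{\mathcal M_\mu}/dq_{\mathcal M})$ is at most
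$$\frac2\delta\sum_u1\{U_{vu}\le\rho_n\}\|z_u-\mu_u\|.$$
The indicators are independent of the errors, so this has second moment at most $C\mathcal E_{t_n}(n-1,k)$. By (5) and Lemma 6,
$$\mathcal K_n\le2\sum_k\mathcal R(n-1,k)+CE_{t_n}\le C\Gamma_n.$$

*Running time.* The number of calls does not depend on the pinned values. It can only increase if we ignore the pins and use the dominating Erdős–Rényi graph. In that graph, the edges at $v$ are independent of the graph with $v$ deleted. Let $c_t$ be the largest expected number of calls over all sizes and all depths up to $t$. Then
$$c_{t+1}\le1+Dc_t+2\sum_{s=0}^t\kappa^{t-s+1}c_s.$$
Induction gives $c_t\le(D+4\kappa+1)^t$, which is polynomial in $n$ at $t=t_n$. Each call does a polynomial amount of additional work. ∎

### B.2 Proof of Corollary 2

Condition on $A$. Let $Q$ be the joint law of $(\omega,X)$ under Algorithm 2. Let $P$ be the product of the law of $\omega$ and the posterior. The weight divided by $p(A)$ is $w=dP/dQ$. By Jensen's inequality,
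$$\mathbb E_P\log(1+w)\le\mathrm{KL}(P\|Q)+\log2=:K.$$
Again by Jensen's inequality, the selected pair has density with respect to $P$ equal to
$$\mathbb E\frac{M}{w+w_2+\dots+w_M}\ge\frac M{w+M}.$$
The total variation error is therefore at most
$$\mathbb E_P\frac w{w+M}\le\frac{\mathbb E_P\log(1+w)}{\log(1+M)}\le\frac K{\log M}.$$
Truncating the weights at $\sqrt M$ gives
$$\mathbb E\Big|\frac1M\sum_iw_i-1\Big|\le M^{-1/4}+2P(w>\sqrt M)\le M^{-1/4}+\frac{4K}{\log M}.$$
Averaging over $A$ proves (3). ∎

## Appendix C. Proofs for the Examples

### C.1 Proof of Theorem 3

Take $\mathcal X$ to be the segment joining the two positions, parametrized by the mean label $s\in[-1,1]$. Put $\bar D=D/2$, so that the threshold is $\bar D\theta^2=1$. We use three published results.

**(F1)** For $\alpha>0$, the map $\mathcal T_\alpha$ has a unique symmetric fixed point, and it attracts every symmetric law. For $\alpha=0$, all symmetric laws other than $\delta_0$ are attracted to one fixed point (Yu and Polyanskiy, 2024). That fixed point differs from $\delta_0$ if $\bar D\theta^2>1$, and equals $\delta_0$ if $\bar D\theta^2<1$ (Evans et al., 2000).

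**(F2)** Observe a uniform sign through independent binary symmetric channels. Inserting an independent flip with a given probability before each channel is at least as informative, in the Blackwell order, as inserting one common flip with that probability. This is the stringy tree comparison of Evans et al. (2000).

**(F3)** If $\bar D\theta^2>1$, there are $c>0$ and a randomized polynomial-time algorithm with the following property. With probability at least $c$ over the labels and the graph, its output $\hat\sigma\in\{\pm1\}^n$ satisfies $\mathbb E|\sigma^{\mathrm T}\hat\sigma|\ge cn$ on every input within $cn$ edge changes of the graph. The expectation is over the algorithm's randomness. This is a weak form of robust recovery (Ding et al., 2021; Mohanty et al., 2024).

*Assumption 1.* Choose $D_1$ on the same side of the threshold as $D$. A centered law with $\mathbb E|s|=2c>0$ dominates the uniform law on $\{\pm c\}$ in convex order, because $\mathbb E|s-t|\ge\max(|t|,c)$ for all $t$. Every nondegenerate $\pi\preceq F$ therefore lies between two nontrivial symmetric laws. Convergence follows from (F1) and Lemma 5(c).

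For continuity, note that limits of fixed points are fixed points. Above the threshold, all the laws $\pi_{\alpha,D'}$ dominate $\pi_{0,D_1}\ne\delta_0$. Their limits are thus nondegenerate, and so are uniquely determined. Below the threshold, there is only one fixed point at each $(\alpha,D')$.

*Assumption 2.* The case $\alpha=1$ is immediate, so fix $\alpha<1$. Write $\pi=\pi_\alpha$ and $K=K_\pi$. Let $Z\sim\mathcal T_0\pi$, which is symmetric and satisfies $|Z|<1$ almost surely. With $s'=(Z+\theta s)/(1+\theta sZ)$,
$$K\Phi(s)=\bar D\,\mathbb E\{(1+\theta sZ)\Phi(s')\},\qquad(K\Phi)''(s)=\bar D\theta^2\,\mathbb E\Big\{\frac{(1-Z^2)^2}{(1+\theta sZ)^3}\Phi''(s')\Big\}. \tag{14}$$
Put $\Phi_0=s^2/2$, $\Phi_{j+1}=(1-\alpha)K\Phi_j$ and $\phi_j=\Phi_j''>0$. These functions are smooth and even.

It suffices to show that $\max\phi_j\to0$. Indeed, if $\max\phi_j\le1/2$, then $\Phi=\sum_{i<j}\Phi_i$ satisfies
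$$(1-\alpha)(K\Phi)''=\Phi''-1+\phi_j\le\varrho\,\Phi''$$
for some $\varrho<1$.

If $\pi=\delta_0$, then $\alpha=0$ and $\bar D\theta^2<1$, and (14) gives $\phi_j=(\bar D\theta^2)^j$. Suppose now that $\pi\ne\delta_0$.

We first compare $\max\phi_j$ with $\min\phi_j$. Put $L_j=\sup_s(1-s^2)|\phi_j'/\phi_j|$. Since $ds'/ds=\theta(1-s'^2)/(1-\theta^2s^2)$, differentiating (14) gives
$$\Big|\frac{\phi'_{j+1}(s)}{\phi_{j+1}(s)}\Big|\le\frac{3}{1-|\theta|}+\frac{|\theta|L_j}{1-\theta^2s^2}.$$
Hence $L_{j+1}\le3/(1-|\theta|)+|\theta|L_j$, and the $L_j$ are bounded. The same display then bounds $(\log\phi_j)'$ uniformly. Thus
$$\max\phi_j\le C\min\phi_j\quad\text{for all }j. \tag{15}$$

Next define the linear functional
$$\Lambda(\Phi)=\mathbb E\{Z\Phi'(Z)\}-\int s\,(K\Phi)'(s)\,\pi(ds).$$
Since $\pi$ is symmetric, the magnitudes $|s_i|$ of the points of $\mathcal M$ are independent of the root label. Given these magnitudes, their signs are outputs of binary symmetric channels with correlations $\theta|s_i|$. Let $g(\tau)$ be the conditional expectation of $\Phi$ at the posterior mean when all these correlations are multiplied by $\tau\in[0,1]$. By Lemma 5(c), the integral in $\Lambda(\Phi)$ equals $\mathbb Eg'(1)$.

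For convex $\Phi$, (F2) gives $g(\tau)\ge\mathbb E\{\Phi(\tau Z)\mid(|s_i|)_i\}$, with equality at $\tau=1$. Therefore
$$g'(1)\le\mathbb E\{Z\Phi'(Z)\mid(|s_i|)_i\}, \tag{16}$$
and $\Lambda(\Phi)\ge0$. For $\Phi_0$ and exactly two channels with squared correlations $p,q\in(0,1)$, the two sides of (16) are
$$\frac{p(1-q)^2+q(1-p)^2}{(1-pq)^2}<\frac{p(1-q)+q(1-p)}{1-pq}.$$
Such configurations have positive probability, so $\Lambda(\Phi_0)>0$.

The function $\Phi_j-(\min\phi_j)\Phi_0$ is convex, so $\Lambda(\Phi_j)\ge\Lambda(\Phi_0)\min\phi_j$. Put $I_j=\int s\Phi_j'(s)\pi(ds)\ge0$. The fixed point equation gives
$$I_j-I_{j+1}=\alpha\Phi_j'(1)+(1-\alpha)\Lambda(\Phi_j)\ge c\min\phi_j.$$
Hence $\sum_j\min\phi_j<\infty$, and (15) gives $\max\phi_j\to0$.

*Assumption 3.* Below the threshold, (a) holds. Above it, apply (F3) at parameter $D'$. Let $W$ be the least number of label and edge changes needed to reach the good event in (F3). The Efron–Stein inequality gives $\operatorname{Var}W\le Cn$. Since $\mathbb P(W=0)\ge c$, we have $\mathbb EW\le C\sqrt n$, and so $\mathbb P(W>cn/8)\le C/n$.

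Pad an $N$-vertex input with $n-N\le\sqrt n$ isolated vertices. Outside an event of probability $C/n$, the result is within $cn/2$ edge changes of a full sample. With probability at least $1-C/n$, the algorithm therefore has $\mathbb E|\sigma^T\hat\sigma|\ge cn/2$. It then achieves $|\operatorname{av}\sigma_u\hat\sigma_u|\ge c/8$ with conditional probability at least $c/4$.

Let $w_\pm$ be the proportions of the two output blocks, and put $t_\pm=\operatorname{av}\sigma_u1\{\hat\sigma_u=\pm1\}$. On success, $|t_+-t_-|\ge c/8$. Also $|t_++t_-|\le c/16$ outside an event of probability $C/n$. Then $t_+$ and $t_-$ have opposite signs, and $|w_+t_--w_-t_+|\ge c/32$. This bounds $|\det S|$, and hence $\mathrm{sc}(S)$, away from zero.

Finally, $\mathrm{Sym}(F)$ is finite, so Corollary 2 gives the stated conclusions. ∎

### C.2 Proof of Theorem 4

Take $D_1=D/2$. In this proof, $C$ depends only on $(d,\delta,\lambda)$. The estimates are written for $D$ and apply equally to each $D'\in[D/2,D]$.

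*Assumptions 1 and 2.* Let $\pi\preceq F$ satisfy $\mathbf M(\pi)\succeq sI_d$ with $s>0$. In the experiment $\mathbb E_\pi$, consider
$$\hat x=\{D\,\mathbf M(\pi)J\}^{-1}\sum_{m\in\mathcal M}m.$$
Given $x$, this has mean $x$ and covariance at most $(Ds)^{-1}I_d$. For a unit vector $v$, the Cauchy–Schwarz inequality gives
$$v^{\mathrm T}\mathbf M(\mathcal T_\alpha\pi)v\ge\mathbb E_\pi\{v^{\mathrm T}\Psi(\mathcal M)\}^2\ge\frac{(v^{\mathrm T}\Delta v)^2}{v^{\mathrm T}\Delta v+(Ds)^{-1}}\ge\frac{D\lambda^2s}{1+D\lambda s}.$$
If $D\lambda^2\ge4$, iterating the last map from any $s>0$ converges to $\lambda-1/(D\lambda)\ge3\lambda/4$. Every nondegenerate orbit therefore enters, and remains in, the convex set
$$\mathcal P=\{\pi\preceq F:\mathbf M(\pi)\succeq\lambda I_d/2\}.$$

For $\pi\in\mathcal P$, the fourth moment formula for compound Poisson sums gives $\mathbb E_\pi\|\hat x-x\|^4\le C/D^2$. Let $V$ be the trace of the covariance matrix of $q_{\mathcal M}$. Since $V\le\mathbb E_\pi(\|\hat x-x\|^2\mid\mathcal M)$, we have $\mathbb E_\pi V^2\le C/D^2$.

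At $m'\in\mathcal X$, the derivative of $\Psi(\mathcal M+m')$ in direction $\xi$ is the covariance of $x$ and $\langle x,\xi\rangle/\langle x,m'\rangle$ under $q_{\mathcal M+m'}$. This law is at most $q_{\mathcal M}/\delta$, so the derivative has norm at most $CV\|\xi\|$. With $\Phi=\|\cdot\|^2$, Lemma 5(b) gives
$$B_{K_\pi\Phi}(\mu,m)\le\frac CD\,B_\Phi(\mu,m),\qquad\pi\in\mathcal P,\quad\mu,m\in\mathcal X. \tag{17}$$

By (17), the function $(C/D)\Phi-K_\pi\Phi$ is convex on $\mathcal X$. For $\pi\preceq\pi'$ in $\mathcal P$, Lemma 5(c) therefore gives
$$\int\Phi\,d(\mathcal T_\alpha\pi'-\mathcal T_\alpha\pi)\le\frac CD\int\Phi\,d(\pi'-\pi).$$
Strassen's martingale coupling gives $W_1(\pi,\pi')^2\le\int\Phi\,d(\pi'-\pi)$. The laws $\mathcal T_\alpha^jF$ decrease to a fixed point $\pi_\alpha\in\mathcal P$ and dominate all other orbits. For large $D$, every nondegenerate orbit thus converges to $\pi_\alpha$.

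As $(\alpha,D')$ varies, limits of these fixed points are fixed points in $\mathcal P$, which gives continuity. Assumption 2 is (17).

*Assumption 3(b).* We use Theorem 1.1 of Le et al. (2017) in the following form. Consider a graph on $N$ vertices with independent edges of probability at most $D/N$. With probability at least $1-1/N$, deleting the edges at any set of at most $10N/D$ vertices leaves an adjacency matrix $A'$ satisfying
$$\|A'-\mathbb EA\|\le C(\sqrt D+\sqrt{d_{\max}}),$$
where $d_{\max}$ is the maximum degree of $A'$.

Apply this conditionally on $X$ to the vertices of degree above $2D$. Their number has mean at most $Ne^{-D/3}$ and variance $O_D(n)$. So, with probability $1-O_D(1/n)$,
$$\|A'-\rho_nXJX^{\mathrm T}\|\le C\sqrt D,\qquad\operatorname{av}x_ux_u^{\mathrm T}\succeq\lambda I_d/2.$$
Let $z_u$ be row $u$ of the best rank-$d$ approximation to $A'$, divided by $\rho_n\sqrt N$. With $L=XJ/\sqrt N$, the first bound gives $\operatorname{av}\|z_u-Lx_u\|^2\le C/D$. The singular values of $L$ lie in $[\sqrt{\lambda/2},1]$.

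Partition the ball of radius $2$ in the span of the $z_u$ into $O_D(1)$ sets of diameter at most $D^{-1/2}$, and add one block for its complement. That last block contains at most a fraction $C/D$ of the vertices. The average within-block variance of the true positions is therefore at most $C/D$.

Let $w_j$ and $\bar x_j$ be the proportion and the mean position of block $j$. For a unit vector $v$ and large $D$,
$$\sum_j|v^{\mathrm T}S_j|\ge\sum_jw_j(v^{\mathrm T}\bar x_j)^2\ge\frac\lambda2-\frac CD\ge\frac\lambda4.$$
This is Assumption 3(b). ∎
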